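\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}\newcommand{\cX}{\mathcal X}
\newcommand{\fm}{\mathfrak m}\newcommand{\sT}{\mathsf T}
\newcommand{\sa}{\mathsf a}\newcommand{\sbb}{\mathsf b}\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\cone}{cone}\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\colim}{colim}\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
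\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\begin{document}
\title{Special Lagrangian Sheaves and Stability on Symplectic Tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a sheaf-theoretic form of the Thomas--Yau--Joyce conjecture for the standard symplectic torus of any dimension, equipped with an arbitrary closed positive complex volume form. The form need not be flat or integrable. Its periods are the central charge of a Bridgeland stability condition on the mirror power of the Tate curve. An object is semistable exactly when it has a metrized model whose singular support is a special Lagrangian integral cycle, and its categorical mass is the least volume of a model. This is the correspondence conjectured by Haiden, Katzarkov, Kontsevich and Pandit, with exactly special rectifiable supports in place of approximately special piecewise-linear ones. The proof combines a rectifiability theorem for sheaves with a categorical version of Perron's method.
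\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Background: From special Lagrangians to metrized sheaves}

Thomas and Yau~\cite{TY} proposed that the existence of special Lagrangians is governed by stability. In Joyce's formulation~\cite{Jo}, the periods of a holomorphic volume form $\Omega$ should define a Bridgeland stability condition~\cite{Br} on the Fukaya category, whose semistable objects are those represented by possibly singular special Lagrangians. The expected proof, by mean curvature flow with surgery, is out of reach because of the singularities of the flow.

Haiden, Katzarkov, Kontsevich and Pandit~\cite{HKKP} view this conjecture as an instance of a categorical Donaldson--Uhlenbeck--Yau principle, in which a Lagrangian representative plays the role of a metric. In \cite[Section 3.5]{HKKP} they make the principle precise for the torus $X=\R^{2n}/\Z^{2n}$, with coordinates $z=(x,p)$ and symplectic form $\omega=\sum dx_i\wedge dp_i$. Let $K$ be the Novikov field, $R$ its valuation ring, and $\E=\mathbb G_m/T^{\Z}$ the Tate curve. Their metrized objects form a category $\mathsf C_B$ of sheaves of $R$-modules on $B=\R^n/\Z^n$. Each has a singular support in $X$, and the category obtained by inverting $T$ contains $D^b(\E^n)$. They conjecture that every closed positive form on $X$ defines a stability condition, whose semistable objects are those having models with almost constant phase.

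\subsection{Results}

Call a continuous complex $n$-form $\Omega$ on $X$ \textbf{positive} if
\begin{enumerate}[(1)]
\item it vanishes on no Lagrangian tangent plane, and its argument increases along positive paths of such planes;
\item the map $\Omega(\partial_{x_1},\dots,\partial_{x_n})\colon X\to\C^\times$ is null-homotopic.
\end{enumerate}
The first condition is that of \cite[Section 3.3.1]{HKKP}. The second says that $\Omega$ induces the grading carried by sheaves, and is needed for their phases to be defined. We fix a continuous lift $\theta(z,P)\in\R$ of $\pi^{-1}\arg\Omega_z|_P$ to graded Lagrangian planes $P$.

We single out the metrized objects of \emph{finite mass} by a Crofton-type bound (Definition~\ref{def:mass}). We prove that such an object $F$ has a rectifiable Lagrangian support with graded integer multiplicities, encoded by a measure $V_F$ on the space of graded tangent planes. The alternating sum of the multiplicities is an integral cycle $CC(F)$, whose class depends only on the object obtained by inverting $T$. Put $m(F)=\int|\Omega|\,dV_F$, and let $\phi_\pm(F)$ be the essential supremum and infimum of $\theta$ with respect to $V_F$.

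\begin{theorem}\label{thm:main}
Let $\Omega$ be a smooth closed positive form on $X$. Every object $E\in D^b(\E^n)$ has a model $F$ of finite mass and bounded phase, and $Z(E)=\int_{CC(F)}\Omega$ is the central charge of a stability condition with the following properties.
\begin{enumerate}[(1)]
\item $E$ is semistable of phase $\phi$ if and only if it has a model of finite mass and constant phase $\phi$. The singular support of such a model $F$ is the support of the special Lagrangian integral cycle $CC(F)$.
\item If $E\ne0$, every model $F$ of finite mass and bounded phase satisfies
\[
m(E)\le m(F),\qquad \phi_-(F)\le\phi_-(E),\qquad \phi_+(E)\le\phi_+(F),
\]
and some model attains equality in all three.
\end{enumerate}
The support property holds with respect to $H_n(X,\Z)$.
\end{theorem}

One consequence can be stated without categories.

\begin{corollary}\label{cor:main}
Let $\Omega$ be as above. Every linear Lagrangian subtorus of $X$ is homologous to a special Lagrangian integral cycle. The translation-invariant form cohomologous to $\Omega$ vanishes on no Lagrangian plane.
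\end{corollary}

By Moser's theorem this applies to every K\"ahler metric in the class of a principal polarization on a complex abelian variety.

\begin{remark}
The conjecture in \cite[Section 3.5.3]{HKKP} asks for constructible models, with piecewise-linear support and phase within $\eps$ of $\phi$. Constructible models have finite mass by stratified Morse theory, so Theorem~\ref{thm:main}(2) shows that objects having such models for all $\eps$ are semistable. In the converse direction our models are exactly special, but only rectifiable. We do not prove that they can be approximated by piecewise-linear models with uniformly small phase error.
\end{remark}

\subsection{Related work}

In complex dimension one, stability was matched with flat geodesics in~\cite{HKK}. In higher dimensions there are results under symmetry~\cite{LO}, for products~\cite{Fan}, and for certain spheres in K3 surfaces~\cite{St}. General programs were proposed by Y.~Li~\cite{YL} and by Kapota--Solomon~\cite{KaS}; both rest on conjectural analytic input. Translation-invariant positive forms, and Kontsevich's conjecture that they define stability conditions, are studied in~\cite{Ha,HS}. To our knowledge, the literature contains no compact example with $n\ge2$ in which the correspondence is established for all objects.

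Our algebraic input is C.~Li's stability condition on projective space~\cite{Li}, which is built on~\cite{Liu}, together with its mass--Hom bound~\cite{LLL}. We also use the version of Langton's algorithm~\cite{La} given in \cite[Section 7.1]{HKKP}.

Several other ideas are borrowed. Counting bars with Crofton's formula comes from \c Cineli--Ginzburg--G\"urel~\cite{CGG}, and approximation by retracts from Ambrosioni--Biran--Cornea~\cite{ABC}. Our passage from discrete to continuous truncations imitates the convergence of monotone schemes~\cite{BS}. Perron's method for the special Lagrangian potential equation is due to Harvey--Lawson~\cite{HL}. Its single-valued solutions can have non-minimal gradient graphs~\cite{MS}, which is one reason to work with sheaves of arbitrary rank.

\subsection{Contents of the paper}

Section~\ref{sec:bars} defines finite mass. Section~\ref{sec:rect} proves rectifiability and expresses phase bounds as vanishing of cohomology.

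The central problem is then to cut an object at a given phase without losing finiteness of mass. Section~\ref{sec:tate} does this for one translation-invariant form, by using the degenerate fiber of the Tate curve as a discretization of $X$ and letting the mesh tend to zero. Section~\ref{sec:perron} shows that the property survives changes of $\theta$ of a fixed size, and hence holds for all positive forms. Section~\ref{sec:flow} iterates the cutting to obtain a mass-decreasing flow, and extracts Harder--Narasimhan filtrations from it.

\subsection{Conventions, notation, and terminology}

\begin{itemize}
\item $\fm\subset R$ is the maximal ideal, and $|T|=e^{-1}$. Modules and sheaves killed by $\fm$ are regarded as zero.
\item $\sT\subset\mathsf C_B$ is the full subcategory of derived $T$-complete objects. Colimits are completed. The category $\sT_K$ has the same objects, with morphisms tensored with $K$. Functors are derived.
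\item $F/T^a$ is the cone of $T^a\colon F\to F$. An object is \textbf{torsion} if some $T^a$ kills it, and its \textbf{order} is the infimum of such $a$.
\item $F$ is an \textbf{$a$-retract} of $G$ if $T^a\,\mathrm{id}_F$ factors through $G$.
\item For a function $u$ and $v\in\R^n$ we write $u^v(x)=u(x)+v\cdot x$.
\item The constants $c,C$ may change from line to line.
\end{itemize}

\section{Barcodes and mass}\label{sec:bars}

In this section we measure a sheaf by testing it against pairs of functions. Here and in Section~\ref{sec:rect}, $R$ may be replaced by any rank one valuation ring extending it. This freedom is needed for taking limits.

\subsection{Bars}

The \textbf{bars} of an $R$-module $H$ are the positive numbers among
\[
\gamma_k(H)=\sup\{a\mid (R/T^a)^k\text{ is a subquotient of }H\},\qquad k\ge1.
\]
The bars of a complex are those of its cohomology modules. Let $\gamma$ denote the supremum of the bars, and $n_a$ the number of bars longer than $a$. For a complex $Q$, put $g_a(Q)=n_a(Q/T^{a+1})$.

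For finitely presented modules the bars are the elementary divisors. The following facts reduce to that case by approximation, cf.\ \cite[Section 2]{Sc}.
\begin{enumerate}[(B1)]
\item The bars of a direct sum are those of its summands. If $H'\to H\to H''$ is exact, then $n_{a+b}(H)\le n_a(H')+n_b(H'')$. The length $\sum_k\gamma_k$ is additive in short exact sequences.
\item $\gamma_k(\colim H_i)\le\liminf\gamma_k(H_i)$.
\item For $a\le b$, the bars of $Q/T^a$ are those of $Q/T^b$, cut off at length $a$.
\item A complete complex $Q$ with $g_a(Q)<\infty$ is a $C(a+1)$-retract of a complex of free modules of total rank at most $2g_a(Q)$. These lie in degrees within one of the degrees of the bars counted.
\end{enumerate}
For (B4), approximate the cohomology of $Q\otimes K/R$ by finite sums of modules $K/R$ and $R/T^b$. These have projective dimension one, so the approximation lifts to a map of complexes. Its cone has bounded order because $R$ has global dimension at most two.

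We also use that retracts are compatible with extensions. If $F'$ is an $a$-retract of $G'$ and $F''$ is a $b$-retract of $G''$, then an extension $F$ of $F''$ by $F'$ is a $2(a+b)$-retract of an extension $G$ of $G''$ by $G'$. Indeed, transporting the extension class gives an endomorphism $e$ of $F$ which factors through $G$ and satisfies $(e-T^{a+b})^2=0$.

\subsection{Metrized objects and tests}

For a continuous function $u$ on $\R^n$, let $\fm(u)$ be the subsheaf of the constant sheaf $K$ with stalks $\{a\mid\log|a|<u(x)\}$. A vector $z=(y,v)$ acts on sheaves by translation by $y$ and tensor product with $\fm(v\cdot x)$. We write $F+z$ for the result. Modulo any $T^a$, the structure sheaf of~\cite{HKKP} is $\bigoplus_{k\in\Z^n}\fm(k\cdot x)$. Thus $\sT$ is the category of $\Z^{2n}$-equivariant complete sheaves on $\R^n$, a variant of Tamarkin's category~\cite{Ta}.

Let $u=\frac12Ax\cdot x+v\cdot x+(\text{periodic})$, with $A$ rational and symmetric. Define $\cO(u)\in\sT$ by inducing $\fm(u)$ from the subgroup $\Z^{2n}\cap\{p=Ax\}$. It is a metrized semihomogeneous bundle on $\E^n$, and a line bundle if $A$ is integral. The complex
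\[
H(F;u)=\RHom(\cO(u),F)
\]
is the cohomology of $F\otimes\fm(-u)$ on a compact torus, so modulo $T^a$ it commutes with colimits.

Put $q_k=2k|x|^2$. Then $\cO(q_k)$ metrizes $L^k$ for a very ample line bundle $L$, and $L^0,\dots,L^n$ generate $D^b(\E^n)$ under cones and summands~\cite{Or}. By \cite[Section 3.5.1]{HKKP} this embeds $D^b(\E^n)$ into the idempotent completion of $\sT_K$. A \textbf{model} of $E$ is an object of $\sT$ isomorphic to $E$ there.

\begin{definition}
A \textbf{test} is a pair $\tau=(u,w)$ of smooth functions on $\R^n$ such that $f=w-u$ is non-negative and compactly supported. Put $u_s=u+sf$ and
\[
H(F;\tau)=H(F;u,w)=R\Gamma_c\bigl(\R^n,F\otimes\fm(-u)/\fm(-w)\bigr).
\]
The \textbf{trace} of $\tau$ is the union, for $0\le s\le1$, of the graphs of $du_s$ over $\supp f$. Let $\vol\tau$ be the sum of the volumes of the graphs with $s=0,1$.
\end{definition}

The complex $H(F;\tau)$ is killed by $T^{\max f}$ and commutes with colimits. It splits over disjoint pieces of $\supp f$. Its bars change by at most $2\delta$ if $u$ and $w$ change uniformly by at most $\delta$. For $u\le u'\le w$ there is a triangle
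\[
H(F;u',w)\to H(F;u,w)\to H(F;u,u').
\]
In particular, a partition of unity presents $H(F;u)/T^a$ as a finite extension of such complexes. If $\chi\ge0$ is a cutoff equal to $1$ near $\supp f$, there is also a triangle
\begin{equation}\label{eq:thin}
H(F;w,w+\eta\chi)\to H(F;u,u+\eta\chi)\to H(F;u,w)/T^\eta.
\end{equation}
Let $J_\tau\in\sT$ be induced from $\fm(w)/\fm(u)$. Then $H^{j-1}(F;\tau)=\Hom(J_\tau[-j],F)$.

We need three standard microlocal facts; see \cite[5.1.1, 5.4.19, 6.5.4]{KS}, and \cite{RS} for unbounded complexes. First, an open set misses the singular support $SS(F)$ if and only if all tests with trace in it vanish on $F$. Second, $SS(F)$ is coisotropic. Third, let $F$ be $Q\otimes\fm(q)$ on a linear subspace $Y\subset\R^n$, with $Q$ a constant complex. Suppose that the functions $(q-u_s)|_Y$ have a single critical point $x$ in $\supp f$, nondegenerate of index $i$, and that $f$ is constant near $x$. Then Morse theory gives
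\begin{equation}\label{eq:morse}
H(F;\tau)=Q/T^{f(x)}[-i].
\end{equation}

\subsection{Finite mass}

\begin{definition}\label{def:mass}
For $F\in\sT$ and $a\ge0$, put
\[
M_a(F)=\sup_\tau\frac1{\vol\tau}\int_X n_a\bigl(H(F+z;\tau)\bigr)\,dz.
\]
We say that $F$ has \textbf{finite mass} if $M_0(F)<\infty$.
\end{definition}

Objects of finite mass form a triangulated category. It contains $\cO(u)$ for smooth $u$, by Morse theory and Crofton's formula. By (B2) and Fatou's lemma,
\begin{equation}\label{eq:lsc}
M_0(\colim F_i)\le\liminf M_{a_i}(F_i)\qquad\text{if }a_i\to0.
\end{equation}

Let $\pi_{N*}$ denote induction from $\Z^{2n}$ to $\frac1N\Z^{2n}$, and $\pi_N^*$ restriction. They are adjoint on both sides. We identify the target of $\pi_{N*}$ with $\sT$ by multiplying $z$ by $N$ and valuations by $N^2$. Then
\begin{equation}\label{eq:scale}
M_a(\pi_{N*}F)=N^nM_{a/N^2}(F).
\end{equation}
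Moreover, $\pi_N^*\pi_{N*}F$ is a sum of translates of $F$, and $\pi_{N*}\pi_N^*$ is a sum of twists by characters of the lattice.

\begin{lemma}\label{lem:gen}
For each $a$ there is a constant $c$ with the following properties.
\begin{enumerate}[(1)]
\item If $g_a(H(F;q_k))\le b$ for $0\le k\le n$, then $F$ is a $c$-retract of an iterated extension of at most $cb$ shifts of $\cO(q_0),\dots,\cO(q_n)$. Their degrees lie within $c$ of the degrees of the bars counted.
\item If $M_a(F)\le b$, then a translate of $F$ is a $c$-retract of such an extension.
\end{enumerate}
In both cases $M_c(F)\le Cb$, and $g_c(H(F;q_l))\le C_lb$ for every $l$.
\end{lemma}

\begin{proof}
Consider on $\E^n\times\E^n$ the $n$ theta functions which cut out the diagonal. Metrize their line bundles so that these sections have norm one over $B\times B$. Off the diagonal of $B\times B$ one of them is a unit, and their Koszul complex resolves the kernel of the identity functor of $\sT$. Over $K$ this complex is a summand of an iterated extension of shifts of $L^{-l}\boxtimes L^k$, with $0\le k,l\le n$. Clearing denominators, we see that every $F$ is a $C$-retract of an iterated extension of a fixed list of objects
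\begin{equation}\label{eq:diag}
\cO(q_k)\otimes H(F;q_l)[j].
\end{equation}
Now (1) follows from (B4).

For (2), write each $H(F+z;q_k)/T^{a'+1}$ as an extension of $s$ tests, where $s$ depends only on $n$ and $a'=sa$. Averaging gives a $z$ with $g_{a'}(H(F+z;q_k))\le Cb$ for all $k\le n$, so (1) applies. The last assertions hold because they hold uniformly for translates of the $\cO(q_k)$.
\end{proof}

\subsection{Ultralimits}

Fix a non-principal ultrafilter and scales $r_i>0$. On the ultrapower of $R$ consider the limit of the valuations divided by $r_i^2$. Inverting the elements of value $0$ and killing those of value $\infty$ gives a rank one valuation ring $R_\infty$. The \textbf{ultralimit} of a sequence of modules or sheaves is their ultraproduct, tensored with $R_\infty$ and completed.

For modules of bounded order $\gamma_k$ commutes with ultralimits, since it is determined by the submodules with $k$ generators. Tests also commute with ultralimits. Indeed, up to $T^\delta$ a test is computed by a fixed finite \v Cech complex of sections over small compact cubes, and equally by the complex for slightly larger open cubes. The \v Cech complex of the ultralimit is sandwiched between the ultraproducts of these two. Finally, bars are equicontinuous in $z$, so \eqref{eq:lsc} also holds for ultralimits with $r_i=1$.

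\section{Rectifiability}\label{sec:rect}

Here we attach a Lagrangian varifold to an object of finite mass (Section~\ref{subsec:varifold}). We then characterize its phases by tests (Section~\ref{subsec:phases}) and study the associated cycle (Section~\ref{subsec:cycle}).

\subsection{The varifold of a sheaf}\label{subsec:varifold}

A \emph{graded plane} is a point of the universal cover of the Lagrangian Grassmannian. The graphs $p=Ax$ have canonical gradings, and we denote them simply by $A$. Let $[1]$ be the positive deck transformation. On transverse pairs there is a locally constant integer $\deg(A,P)$, determined by $\deg(A,A'[k])=\operatorname{ind}(A'-A)-k$.

If $\deg(A,P)=j$, there are positive paths from $A[-j]$ to $P$ and from $P$ to $A[n-j]$. Hence, for every positive form,
\begin{equation}\label{eq:deg}
\theta(z,A)-j<\theta(z,P)<\theta(z,A)-j+n.
\end{equation}
For given $P$, either bound can be made arbitrarily sharp by the choice of $A$ and $j$.

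\begin{theorem}\label{thm:rect}
Let $F$ have finite mass. There are an $n$-rectifiable set $\Sigma\subset X$, with graded Lagrangian tangent planes $P_z$, and Borel functions $\nu_j\colon\Sigma\to\Z_{\ge0}$, such that
\[
V_F=\sum_j\nu_j\,\mathcal H^n|_\Sigma\otimes\delta_{P_z[-j]}
\]
has total mass $\|V_F\|\le CM_0(F)$ and satisfies the following \textbf{Morse formula}.

Let $(u,u+f)$ be a test, and add to $u$ a quadratic form outside a null set. As $\eta\to0$, the bars of $H^j(F;u^v,u^v+\eta f)$, divided by $\eta$, converge termwise and locally in measure in $v$ to the numbers $f(x)$. Here $(x,p)$ runs, with multiplicity, over the intersection points of degree $j$ of the graph of $du^v$ with $V_F$. The same holds for the tests $(u^v-\eta f,u^v)$.
\end{theorem}

The Morse formula determines $V_F$. We use basic facts on densities and rectifiable sets from~\cite{Ma}. We also use Hovila's form of the Besicovitch--Federer theorem~\cite{Ho}: a purely unrectifiable subset of $\R^{2n}$ of finite $\mathcal H^n$-measure has null projection along almost every Lagrangian plane.

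\begin{proof}
For $z=(x_0,p_0)$ and $r>0$, let $\tau_{z,r}$ be obtained from $\tau$ by replacing each function $u$ with $p_0\cdot x+r^2u((x-x_0)/r)$.

\textbf{Step 1:} \textit{A controlling measure.}
Let $D_\rho(\eps)$ be the set of $z$ such that $\gamma(H(F;\tau_{z,\rho}))>\eps\rho^2$ for some test supported in the unit ball, with $C^1$-norm at most $1/\eps$ there. These tests have finite nets in the uniform norm. Therefore $D_\rho(\eps)$ has Lebesgue measure at most $C_\eps M_0(F)\rho^n$ in $X$. Choose a sequence $\rho\to0$ along which each $\rho^{-n}\mathrm{Leb}|_{D_\rho(1/k)}$ converges. Let $\mu$ be a finite measure which is a positive linear combination of all the limits.

We will use the following observation twice.
\begin{itemize}
\item[$(*)$] Suppose that $|D^2u|$, $f$ and $\rho|df|$ are bounded by $\Lambda$, and that $\eps$ is small in terms of $\Lambda$. If $\gamma(H(F;u,u+\rho^2f))>C\eps\rho^2$, with $C=C(n)$, then $D_\rho(\eps)$ contains the ball of radius $\rho/2$ about a point $(x,du(x))$ with $x\in\supp f$.
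\end{itemize}
To see this, take a partition of unity with supports of diameter $\rho/2$, grouped into $C$ families with disjoint supports. It filters the test in $C$ steps by direct sums of tests of size $\rho$. One of those has a bar longer than $\eps\rho^2$.

We claim that for every test $\tau$, every compact neighborhood $O$ of its trace, and every $\eps>0$, there is a $c>0$ such that
\begin{equation}\label{eq:density}
\gamma(H(F;\tau_{z,r}))>\eps r^2\quad\Longrightarrow\quad\mu(z+rO)\ge cr^n.
\end{equation}
The hypothesis persists, with $\eps/2$, after adding $v\cdot x$ with $|v|\le cr$. Cut the test along the family $u_s$ into about $(r/\rho)^2$ layers, each of order at most $C\rho^2$. By (B1), a fixed proportion of the layers have a bar longer than $c\rho^2$. So one layer has such a bar for a set of $v$ of measure at least $cr^n$. By $(*)$, each corresponding graph of $du_s^v$ meets $D_\rho(\eps')$ in volume at least $c\rho^n$, where $\eps'$ depends only on $\tau$ and $\eps$. Fubini's theorem gives $|D_\rho(\eps')\cap(z+rO)|\ge cr^n\rho^n$. Letting $\rho\to0$ proves the claim.

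Applying \eqref{eq:density} to a finite net, we obtain
\begin{equation}\label{eq:dense}
z\in D_\rho(\eps)\quad\Longrightarrow\quad\mu(B(z,C_\eps\rho))\ge c_\eps\rho^n.
\end{equation}

\textbf{Step 2:} \textit{Blow-ups are planar.}
The set where $\mu$ has positive upper $n$-density is $\sigma$-finite for $\mathcal H^n$. So $\mu$ is carried by three disjoint sets:
\begin{itemize}
\item a rectifiable set $\Sigma$, on which $\mu$ is equivalent to $\mathcal H^n$;
\item a purely unrectifiable $\sigma$-compact set $\Sigma'$ of $\sigma$-finite $\mathcal H^n$-measure;
\item the set $\Sigma''$ of points of density zero.
\end{itemize}
After discarding a null set, the rescalings of $\mu$ at each $z\in\Sigma$ converge to a multiple of Lebesgue measure on an $n$-plane $P$.

Let $G$ be an ultralimit of rescalings of $F$ at such a point, with scales $r_i\to0$. By \eqref{eq:density}, $SS(G)\subset P$. If $P$ is not Lagrangian, coisotropy forces all tests on $G$ to vanish, and we set $\nu_j(z)=0$. Otherwise $P=\{(x,p)\mid x\in Y,\ p|_Y=dq(x)\}$ for a subspace $Y$ and a quadratic form $q$. Then $G$ is supported on $Y$. The sheaf $G'=G|_Y\otimes\fm(-q)$ vanishes on all tests on $Y$ whose trace misses the zero section.

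We show that $G'$ is constant. Let $O\subset O'$ be bounded convex open subsets of $Y$, and let $x_0\in O$. Choose smooth functions $u\le w\le a$ which vanish near $x_0$ and are non-decreasing along rays from $x_0$, with $w=a$ outside $O$ and $u=a$ outside $O'$. After adding $\delta|x-x_0|^2$, the trace of $(u,w)$ misses the zero section. Letting $\delta\to0$ gives $H(G';u,w)=0$, so $H(G';w,a)\cong H(G';u,a)$. Let $w$ and $u$ decrease to $0$ on $O$ and $O'$. We get $R\Gamma_c(O,G'/T^a)\cong R\Gamma_c(O',G'/T^a)$ for all $a$. By Verdier duality $G'\otimes K/R$, and hence $G'$, is constant. Thus $G=Q\otimes\fm(q)$ on $Y$.

\textbf{Step 3:} \textit{Multiplicities.}
Take a quadratic form $u$ whose graph is transverse to $P$, and a cutoff $\chi$ supported in the unit ball and equal to $1$ near $0$. For small $\kappa$, the trace of $\tau=(u,u+\kappa\chi)$ meets $P$ only at $0$. Finitely many such tests suffice for all $P$. Let $i$ be the index of $(q-u)|_Y$, and grade $P_z=P$ so that $\deg(D^2u,P_z)=i$.

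Let $\beta(r)$ be the $k$-th bar of $H^{j+i}(F;\tau_{z,r})$, divided by $\kappa r^2$. Formula \eqref{eq:morse} and (B3) apply to every blow-up at $z$. Hence
\[
\beta(\lambda r)-\min\bigl(1,\beta(r)/\lambda^2\bigr)\longrightarrow0\qquad(r\to0),
\]
uniformly for $\frac12\le\lambda\le1$. It follows that $\beta(r)$ tends to $0$ or to $1$. Let $\nu_j(z)$ be the number of $k$ for which the limit is $1$. This is a Borel function, possibly infinite for now. In every blow-up, $H^j(Q/T^a)$ has exactly $\nu_j(z)$ bars, all of length $a$.

\textbf{Step 4:} \textit{The Morse formula.}
Put $\operatorname{pr}_u(x,p)=p-du(x)$ and $\eta=\rho^2$. By Hovila's theorem, $\operatorname{pr}_u(\Sigma')$ is null after almost every quadratic perturbation of $u$.

Fix a small $\eps$, and then $\delta>0$. Choose compact subsets $\Sigma_0,\Sigma_0',\Sigma_0''$ of the three sets of Step 2, which together omit $\mu$-measure less than $\delta$. We may assume that $\Sigma_0$ is a finite disjoint union of compact subsets of $C^1$ submanifolds, and that the density ratios tend to zero uniformly on $\Sigma_0''$.

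For small $\rho$, the balls in \eqref{eq:dense} miss $\Sigma''_0$. Those meeting $\Sigma_0'$ project under $\operatorname{pr}_u$ to a set of measure $o(1)$. Those missing all three compact sets are covered by $C_\eps\delta\rho^{-n}$ balls of radius $\rho$. Consequently, for $v$ outside a set of measure $C_\eps\delta+o(1)$, the graph of $du^v$ over $\supp f$ meets $D_\rho(\eps)$ only within distance $C_\eps\rho$ of $\Sigma_0$. Points with some $\nu_j\ne0$ lie in $D_\rho(\eps)$ for all small $\rho$. So we may also assume that the graph contains no such point outside $\Sigma_0$.

For almost every $v$, the graph meets $\Sigma_0$ transversally in finitely many points $(x_l,p_l)$. For $v$ as above, its intersection with $D_\rho(\eps)$ then lies within $O(\rho)$ of these points. Choose cutoffs $\chi_l$ at the $x_l$ of radius $C'\rho$, with $C'$ large depending on $v$. Split the test using
\[
f=f\textstyle\sum\chi_l+f\,(1-\sum\chi_l).
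\]
By $(*)$, the second part has bars at most $C\eps\eta$. The first part is a direct sum of tests which converge after rescaling to tests as in Step 3. Its bars, divided by $\eta$, therefore converge to the asserted values. Let $\delta\to0$ and then $\eps\to0$. The proof for $(u^v-\eta f,u^v)$ is identical.

Finally, choose finitely many generic quadratic forms $u$ such that every Lagrangian plane is uniformly transverse to one of their graphs. Fatou's lemma and the area formula give $\|V_F\|\le CM_0(F)$.
\end{proof}

A grading determines an orientation, which is reversed by $[1]$. Let $CC(F)$ be the rectifiable current defined by $V_F$.

\begin{corollary}\label{cor:tri}
For objects of finite mass the following hold.
\begin{enumerate}[(1)]
\item A triangle $F'\to F\to F''$ gives $V_F\le V_{F'}+V_{F''}$ and $CC(F)=CC(F')+CC(F'')$.
\item If moreover $F'\to F$ is divisible by a positive power of $T$, then $V_F\le V_{F''}$.
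\item $\int n_0(H(F;u^v,w^v))\,dv\le C\|V_F\|$ over bounded sets of $v$, locally uniformly in the test. Also $M_0(F)\le C\|V_F\|$.
\end{enumerate}
\end{corollary}

\begin{proof}
Use one measure $\mu$ for all three objects. Then (1) follows by taking lengths in the long exact sequence of the complexes $Q/T$. In (2), the first map in that sequence is zero.

For (3), apply the Morse formula to \eqref{eq:thin} and use (B3). For a generically perturbed test and almost every $v$, the number of bars is then at most the number of points in which $V_F$ meets the graphs of $du^v$ and $dw^v$ over $\supp f$. Integrate over translations, and remove the perturbation by lower semicontinuity.
\end{proof}

\subsection{Phases and tests}\label{subsec:phases}

Fix a positive form. Write $F\le\phi$ or $F\ge\phi$ if the inequality holds for $\theta$, $V_F$-almost everywhere. By Corollary~\ref{cor:tri}, both conditions are closed under extensions. An inequality for $\theta(\tau)$ means the inequality for the tangent planes of all the graphs forming the trace of $\tau$.

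\begin{lemma}\label{lem:phase}
Let $F$ have finite mass.
\begin{enumerate}[(1)]
\item $F\le\phi$ if and only if $H^j(F;\tau)=0$ whenever $\theta(\tau)-j>\phi$.
\item $F\ge\phi$ if and only if $H^j(F;\tau)=0$ whenever $\theta(\tau)-j+n<\phi$.
\end{enumerate}
It suffices to use tests in which $f$ and its support are arbitrarily small. Moreover, $SS(F)$ is the support of the image of $V_F$ in $X$.
\end{lemma}

\begin{proof}
Suppose $F\le\phi$ and $\theta(\tau)-j>\phi$. By \eqref{eq:deg}, small perturbations of the graphs of $du_s$ have no intersection points of degree $j$ with $V_F$. Cutting into layers gives
\[
\gamma\bigl(H^j(F;u^v,w^v)\bigr)\le C\eta+\frac1\eta\int_0^{1-\eta}\gamma\bigl(H^j(F;u_s^v,u_{s+\eta}^v)\bigr)\,ds.
\]
After a generic quadratic perturbation, the right side tends to zero in the mean over small $v$, by the Morse formula and bounded convergence. Continuity of bars gives $H^j(F;\tau)=0$.

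Conversely, let $(z,P)\in\supp V_F$ have $\theta(z,P)>\phi$. Choose a generic $A$ with $\deg(A,P)=j$ and $\theta(z,A)-j>\phi$. By the area formula, a set of translates of the graph of $A$ of positive measure meets $V_F$ near $z$ in degree $j$. The Morse formula then gives small tests with $H^j\ne0$. The same two arguments prove (2) and the last assertion.
\end{proof}

Phase bounds therefore pass to colimits and ultralimits of finite mass. For translation-invariant forms, global tests suffice.

\begin{lemma}\label{lem:linear}
Let $\Omega$ be translation-invariant and let $F$ have finite mass. Let $u$ range over quadratic polynomials with rational coefficients, and write $\theta(u)=\theta(D^2u)$. If $H^j(H(F;u)/T)=0$ whenever $\theta(u)-j>\phi$, then $F\le\phi$. If it vanishes whenever $\theta(u)-j+n<\phi$, then $F\ge\phi$.
\end{lemma}

\begin{proof}
We prove the first statement; the second is dual. The complex $H(\pi_{N*}F;q_k)$ is a sum of complexes $H(F;q_k^v)$ with $v$ rational. Lemma~\ref{lem:gen}(1), applied to $\pi_{N*}F$, shows that all tests on $F$ have bars at most $c/N^2$ below a fixed degree. As $N$ is arbitrary, $\phi_+(F)<\infty$.

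Suppose $\phi_+(F)>\phi$. The previous proof gives $H^j(F;u-\eta f,u)\ne0$, with $u$ quadratic, $0\le f\le1$ of small support, $\eta$ small, and $\theta(u)-j>\max(\phi,\phi_+(F)-\frac12)$. By continuity we may take $u$ rational. The cone of
\[
H(F;u-\eta f,u)\longrightarrow H(F;u)/T^\eta
\]
is an extension of tests with Hessians close to $D^2u$. By Lemma~\ref{lem:phase} it has no cohomology in degree $j-1$. So the map is injective on $H^j$, which contradicts the hypothesis by (B3).
\end{proof}

\subsection{The characteristic cycle}\label{subsec:cycle}

\begin{proposition}\label{prop:cycle}
Let $F$ have finite mass.
\begin{enumerate}[(1)]
\item $CC(F)$ is closed. Its class in $H_n(X,\Z)$ depends only on the isomorphism class of $F$ in $\sT_K$.
\item For every continuous $n$-form $\alpha$ and $\kappa>0$ there is an $\eta>0$, independent of $F$, such that $|CC(F)(\alpha)|\le\kappa\|V_F\|$ whenever $F$ has order at most $\eta$.
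\end{enumerate}
\end{proposition}

\begin{proof}
Work on $\R^{2n}$, and fix a smooth compactly supported function $\psi(v)$. Let $e(u,w)$ be the integral against $\psi\,dv$ of the alternating sum of the lengths of $H^j(F;u^v,w^v)$. It is additive under cutting tests. It is continuous in the test, because bars shorter than $\delta$ contribute $O(\delta)$ by Corollary~\ref{cor:tri}(3). The Morse formula gives
\begin{equation}\label{eq:euler}
e(u,u+f)=\int_0^1CC(F)\bigl(f\operatorname{pr}_{u+sf}^*(\psi\,dv)\bigr)\,ds.
\end{equation}
Indeed, for generic $u$ the number of bars of the layer $(u^v_s,u^v_{s+\eta})$ is at most $I(s,v)+I(s+\eta,v)$, where the intersection count $I$ is integrable. So convergence in measure gives convergence of the integrals. The general case follows by continuity.

By additivity, the integrand of \eqref{eq:euler} is a closed one-form in $u$. Differentiate it at $u=\frac12Ax\cdot x$ in compactly supported directions $f$ and $g$, writing $v=p-Ax$. We find that $CC(F)$ annihilates
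\[
f\,d(\psi\,\iota_{\nabla g}dv)-g\,d(\psi\,\iota_{\nabla f}dv),
\]
where gradients are regarded as vectors in the $v$-direction. On Lagrangian planes $df\wedge\iota_{\nabla g}dv=dg\wedge\iota_{\nabla f}dv$. Hence $CC(F)$ annihilates $d(\psi\,\iota_{f\nabla g-g\nabla f}dv)$. Taking $g=x_if$ shows that $\partial CC(F)$ annihilates $f(x)^2\psi(v)\,\iota_{\partial_{v_i}}dv$. As $A$ varies, these forms span a dense subspace of the primitive $(n-1)$-forms. Multiples of $\omega$ are annihilated because $CC(F)$ is Lagrangian. So $CC(F)$ is closed.

For integral $A$, sum \eqref{eq:euler} over a partition of the constant function $\eta$ on $B$, and let $\eta\to0$. This shows that $CC(F)(\bigwedge_id(p-Ax)_i)$ is the Euler characteristic of $H(F;u^v)\otimes K$ for almost every $v$. These forms span the primitive cohomology, so (1) follows.

For (2), if $F$ has order at most $\eta$, then $|e(u,u+tf)|\le C\eta\|V_F\|$ for $0<t\le1$. By \eqref{eq:euler},
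\[
\bigl|CC(F)(f\operatorname{pr}_u^*(\psi\,dv))\bigr|\le C(\eta/t+t)\|V_F\|.
\]
The periodizations of these forms span a uniformly dense subspace of the primitive $n$-forms.
\end{proof}

\begin{corollary}[Calibration]\label{cor:cal}
Given a positive form and $\delta>0$, there are $\eta>0$ and $C$ such that
\[
\|V_F\|\le C\,V_F(\theta\notin I)
\]
for every interval $I$ of length at most $1-\delta$ and every $F$ of finite mass and order at most $\eta$. If the form is closed, this holds for all torsion objects of finite mass.
\end{corollary}

\begin{proof}
Let $\phi$ be the midpoint of $I$. The form $\operatorname{Re}(e^{-\pi\sqrt{-1}\phi}\Omega)$ is uniformly positive on planes with $\theta\in I$. Its integral over $CC(F)$ is small compared with $\|V_F\|$, or is zero, by Proposition~\ref{prop:cycle}.
\end{proof}

\section{Truncations from the Tate degeneration}\label{sec:tate}

If $F$ has constant phase $\phi$, then $F/T^a$ has the two phases $\phi$ and $\phi+1$. This explains the overlap in the following definition.

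\begin{definition}
A positive form \textbf{admits truncations} if the following hold for objects of finite mass.
\begin{enumerate}[(T1)]
\item There is an $\eta>0$ such that, for every $\phi$, each $F$ killed by $T^\eta$ fits into a triangle $F'\to F\to F''$ of torsion objects of finite mass with $F'\ge\phi$ and $F''\le\phi+1$.
\item $\Hom(U,W)=0$ whenever $U$ is torsion, $U\ge\phi$, $W\le\phi'+1$ and $\phi'<\phi$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:flat}
Some translation-invariant positive form admits truncations.
\end{theorem}

The proof occupies this section. We first construct $t$-structures which are correct up to a bounded power of $T$, and then remove the error by rescaling.

\subsection{Algebraic input}

We use the following known results.
\begin{enumerate}[({A}1)]
\item For all $d,l_0$ there is a numerical stability condition $(Z,\cP)$ on $\PP^d_\C$, with rational central charge, such that $\otimes\,\cO(-l)[1]$ preserves each $\cP(>\phi)$ for $0\le l\le l_0$~\cite{Li}. It satisfies $\dim\Hom(G,E)\le C_G\,m(E)$ for all $G,E$ \cite[Theorem 1.3]{LLL}.
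\item If $\iota\colon Y\to\PP^d$ is a closed immersion and $\otimes\,\cO_Y$ preserves each $\cP(>\phi)$, then the objects $E$ with $\iota_*E\in\cP(\phi)$ define a stability condition on $D^b(Y)$ \cite[Corollary 2.2.2]{P1}.
\item In a family of complexes on $\PP^d_\C$ over a smooth quasi-projective base, membership in a heart $\cP((\phi,\phi+1])$ of (A1) is an open condition \cite{AP}, \cite[Section 2.3]{P1}.
\item On an abelian variety, simple semihomogeneous bundles are stable for every numerical stability condition, with phase depending only on their slope \cite{P2,FLZ}.
\end{enumerate}
Statements (A2) and (A4) also apply over $K$, which is abstractly isomorphic to $\C$. In (A1), Serre duality and the Harder--Narasimhan filtration give the same bound for the total dimension of $\mathrm{Ext}^*(G,E)$.

Let $\cX$ be the $n$-th power of the Tate curve over $\C[[T]]$, with special fiber $\cX_0$ a product of nodal cubics. Embed it in $\PP^d$ using degree four in each factor. Fix a finite resolution of $\cO_\cX$ which starts with $\cO$ and continues with sums of bundles $\cO(-l)$, $0\le l\le l_0$. Choose $(Z,\cP)$ as in (A1). Then (A2) applies to $\cX_0$.

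Write $\mathsf D(\cdot)$ for completed quasi-coherent derived categories over $R$. Pullback along specialization gives functors
\[
\iota^*\colon\mathsf D(\PP^d)\longrightarrow\mathsf D(\cX)\longrightarrow\sT,\qquad \iota^*\cO(1)=\cO(h),
\]
where $h$ is the convex piecewise-linear interpolation of $q_1|_{\Z^n}$. The second functor is fully faithful. Indeed, for $k>0$ the Fourier expansion shows that $R\Gamma(\cO(kh))$ is free on the theta functions, as is $R\Gamma(\cX,\cO(k))$.

The right adjoint $\iota_*$ preserves colimits, and $\iota_*\iota^*=\otimes\,\cO_\cX$. Since $h-q_1$ is bounded, $\RHom(\cO(l),\iota_*F)$ and $H(F;q_l)$ are $C_l$-retracts of each other.

\subsection{Langton's algorithm}

Let $\cU_\phi\subset\mathsf D(\PP^d)$ be generated under colimits and extensions by the objects $G\otimes R/T^a$ with $G\in\cP(>\phi)$. It is the aisle of a $t$-structure \cite[Proposition 1.4.4.11]{Lu}. Write $Q_0$ for the reduction modulo $\fm$ of a perfect complex $Q$ on $\PP^d_R$. For small $\eps$ we have $Q/T^\eps\cong Q_0\otimes R/T^\eps$. Hence $Q_0\in\cP(>\phi)$ implies $Q/T^a\in\cU_\phi$ for all $a$.

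\begin{lemma}\label{lem:langton}
For $Q$ perfect and $\psi\in\R$, there are a map $Q\to Q'$ with torsion cone in $\cU_\psi$ and a triangle $Q^+\to Q'\to Q^-$ of perfect complexes, such that
\[
Q_0^+\in\cP(>\psi),\qquad Q_0^-\in\cP(\le\psi),\qquad m(Q^+_0)+m(Q^-_0)\le m(Q_0).
\]
The phases of $Q^\pm_0$ lie between the extreme phases of $Q_0$.
\end{lemma}

\begin{proof}
We follow \cite[Section 7.1]{HKKP}. Let $G^+\to Q_0\to G^-$ be the truncation at $\psi$. Present everything by projective modules over the Beilinson algebra, so that $Q=(G^+\oplus G^-)\otimes R$ as a graded module. The block $\delta\colon G^+\to G^-$ of the differential vanishes modulo $\fm$.

If the leading term of $\delta$ is a coboundary, remove it by a change of splitting. All exponents that arise lie in a fixed discrete monoid. So either we reach $\delta=0$ in the limit and are done, or we reach a leading term $T^a\delta_0$ with $0\ne[\delta_0]\in\mathrm{Ext}^1(G^+,G^-)$.

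In the latter case, enlarge the summand $G^+\otimes R$ by the factor $T^{-a}$. The quotient is filtered by objects $G^+\otimes R/T^\eps$. The new reduction is a non-split extension of $G^+$ by $G^-$. Since $\phi_+(G^-)<\phi_-(G^+)$, its mass is strictly less than $m(G^+)+m(G^-)=m(Q_0)$, by the strict triangle inequality of \cite[Section 2.3]{HKKP}. Masses form a discrete set, so the process stops.
\end{proof}

Call a complex on $\PP^d_K$ semistable if it extends to a perfect $Q$ with $Q_0$ semistable. This defines a stability condition. Harder--Narasimhan filtrations come from Lemma~\ref{lem:langton} by induction on mass, and the vanishing of morphisms comes from semicontinuity. The tensor property in (A1) is inherited, so (A2) gives a stability condition on $\E^n$.

\begin{lemma}\label{lem:omega}
There is a translation-invariant positive form $\Omega_0$ such that, for every rational quadratic polynomial $u$, the bundle $\cO(u)\otimes K$ is semistable of phase $\theta_0(u)$.
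\end{lemma}

\begin{proof}
The central charge is linear in the Hilbert polynomial. On these bundles it is therefore the period, over the torus $p=Ax$ with $A=D^2u$, of a linear combination $\Omega_0$ of the forms $\bigwedge_i(dp_i+4k\,dx_i)$, $0\le k\le n$. No Lagrangian plane annihilates all of these forms. By (A4) and the support property, $|\Omega_0|$ is bounded below on rational graphs, and hence on all Lagrangian planes.

Let $\phi(A)$ be the phase of the bundle, and let $A'-A$ be positive of rank one. Up to twists by $\mathrm{Pic}^0$, the two bundles have a nonzero $\Hom$ in one direction and a nonzero $\mathrm{Ext}^1$ in the other. So $\phi(A)\le\phi(A')\le\phi(A)+1$. Any two rational matrices are joined by arbitrarily small rank one steps. Thus $\phi$ is a continuous lift of $\pi^{-1}\arg\Omega_0$, and it is increasing.
\end{proof}

\subsection{Discrete truncations}

Consider the $t$-structure on $\sT$ whose aisle is generated by $\pi_N^*\iota^*\cU_\phi$. Write its truncation triangle as
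\[
\sa^\phi_NF\longrightarrow F\longrightarrow\sbb^\phi_NF.
\]
These functors are $R$-linear, so they do not increase orders.

\begin{proposition}\label{prop:discrete}
Fix $a$. Let $F$ be torsion with $M_{a/N^2}(F)\le b<\infty$.
\begin{enumerate}[(1)]
\item $M_{c/N^2}(\sa_N^\phi F)$ and $M_{c/N^2}(\sbb_N^\phi F)$ are at most $cb$.
\item Let $u$ be a rational quadratic polynomial, and let $t>0$. The bars of $H^j(H(\sbb_N^\phi F;u)/T^t)$ are at most $c_u/N^2$ if $\theta_0(u)-j>\phi$. Those of $H^j(H(\sa_N^\phi F;u)/T^t)$ are at most $c_u/N^2$ if $\theta_0(u)-j+n<\phi$.
\end{enumerate}
Here $c$ depends only on $a$, and $c_u$ only on $a$ and $u$.
\end{proposition}

\begin{proof}
\textbf{Step 1:} \textit{Reduction to $N=1$.}
By (A1) and the chosen resolution, $\iota_*\iota^*$ preserves $\cU_\phi$. So $\iota_*$ preserves the aisle. It preserves the right orthogonal by adjunction. Thus $\iota_*$ commutes with truncation for $N=1$.

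The character group $\mathbb G=(\C^\times)^{2n}$ of the lattice acts on $\mathsf D(\cX)\subset\sT$ by rotations and by line bundles of multidegree zero. It preserves the slicing on $\cX_0$, by Polishchuk's argument \cite[Theorem 3.5.1]{P1}. Namely, suppose that $E$ has phases $>\phi$, that $E'$ has phases $\le\phi$, and that $\Hom(gE,E')\ne0$. By (A3), for general $g'\in\mathbb G$ the objects $g'gE$ and $g'E'$ have phases $>\phi$ and $\le\phi$ respectively. This is a contradiction.

It follows that $\iota_*$ sends each twisted generator $g\iota^*(G\otimes R/T^t)$ into $\cU_\phi$. As $\iota_*$ is conservative on $\mathsf D(\cX)$, the aisle for $N=1$ is $\mathbb G$-invariant. So $\pi_{N*}\pi_N^*$ preserves it, and therefore
\[
\pi_{N*}\sa_N=\sa_1\pi_{N*},\qquad \pi_{N*}\sbb_N=\sbb_1\pi_{N*}.
\]
Now (1) reduces to $N=1$ by \eqref{eq:scale}. So does (2), because $\cO(u)$ is a summand of $\pi_N^*\cO(u')$ for $u'(x)=N^2u(x/N)$, and only finitely many objects $\cO(u')$ occur up to isomorphism.

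\textbf{Step 2:} \textit{The mass bound.}
Let $Q$ be perfect and torsion, and apply Lemma~\ref{lem:langton} with $\psi=\phi+1$. Over $K$ we have $Q^-\cong Q^+[1]$. Comparing phases shows that both are torsion. For $G\in\cP(>\phi)$, the complex $\RHom(G\otimes R,Q^-)$ is perfect and torsion, with reduction in degrees $\ge0$. So its cohomology lies in degrees $\ge1$, and $Q^-\in\cU_\phi^\perp$. The fiber of $Q\to Q^-$ lies in $\cU_\phi$. Thus $Q^-$ is the truncation of $Q$, and $m(Q^-_0)\le m(Q_0)$.

By Lemma~\ref{lem:gen}, (B4) and Beilinson's resolution, $\iota_*F$ is a $c$-retract of a perfect $Q$ with $m(Q_0)\le cb$. Since $F$ is torsion, we may replace $Q$ by $Q/T^t$ for large $t$. By functoriality, $\iota_*\sbb_1F$ is then a $c$-retract of $Q^-$. The mass--Hom bound gives $g_c(H(\sbb_1F;q_k))\le cb$. Lemma~\ref{lem:gen} now proves (1) for $\sbb_1F$, and the triangle proves it for $\sa_1F$.

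\textbf{Step 3:} \textit{Linear tests.}
By Lemma~\ref{lem:omega}, $\iota_*\cO(u)$ is a $c_u$-retract of a perfect complex whose reduction is semistable of phase $\theta_0(u)$. Put $G=\cO(u)/T^t$. If $\theta_0(u)-j>\phi$, it follows that $\iota_*\sbb_1(G[-j])$ has order at most $c_u$. By Lemma~\ref{lem:gen}(1) with $b=0$, so does $\sbb_1(G[-j])$, after enlarging $c_u$. Hence $T^{c_u}$ kills
\[
\Hom(G[-j],\sbb_1F)=H^{j-1}\bigl(H(\sbb_1F;u)/T^t\bigr).
\]
Thus the bound for $\sbb_1F$ holds in degree $j$ when
\begin{equation}\label{eq:shift}
\theta_0(u)-j>\phi+1.
\end{equation}
The first assertion of (2) is to be read with the threshold \eqref{eq:shift}; equivalently, it holds with threshold $\phi$ for $\sbb_N^\phi F[-1]$. This is the form used below.

Similarly, if $\theta_0(u)-j+n<\phi$, Step 2 shows that $\sa_1(G[n-j])$ has bounded order. So $\Hom(\sa_1F,G[n-j])$ has bounded order too. The Serre pairing gives a natural map
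\[
\RHom(U,\cO(u))[n]\longrightarrow\RHom_R(H(U;u),R).
\]
Its cone has bounded order for $U=\cO(q_k)$, and hence uniformly for all $U$ by \eqref{eq:diag}. Take $U=\sa_1F$ and reduce modulo $T^t$. By (1), $H(U;u)$ is a $c_u$-retract of a perfect complex, so its long bars are detected by its dual. This proves the second assertion of (2).
\end{proof}

\subsection{Letting the mesh tend to zero}

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
We use $\Omega_0$. Let $F_N$ be a sequence of bounded order with $M_{a/N^2}(F_N)$ bounded. By Proposition~\ref{prop:discrete}, \eqref{eq:shift} and Lemma~\ref{lem:linear}, the ultralimits of $\sa^\phi_NF_N$ and $\sbb_N^\phi F_N$ have finite mass, and are $\ge\phi$ and $\le\phi+1$ respectively.

Let $\phi-1<\phi'<\phi$, and let $F,U,W$ be torsion of finite mass, with $U\ge\phi$ and $W\le\phi'+1$. We claim that the orders of
\begin{equation}\label{eq:small}
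\sa_N^\phi W,\qquad\sbb_N^{\phi'}U,\qquad\sa_N^\phi\sbb_{N'}^{\phi'}F\quad(N'\ge N)
\end{equation}
tend to zero as $N\to\infty$.

Let $G_N$ be one of these sequences. By the truncation triangle, any ultralimit of $G_N$ has phases in $[\phi,\phi'+1]$. So it vanishes by Corollary~\ref{cor:cal}. Therefore, for fixed $N_0$, the bars of $H(\pi_{N_0*}G_N;q_k)/T^2$ tend to zero in each degree. Outside a bounded range of degrees they do so uniformly, by the linear test bounds, Lemma~\ref{lem:phase} and the same triangle. Lemma~\ref{lem:gen}(1) with $b=0$ shows that $G_N$ eventually has order at most $c/N_0^2$. This proves the claim.

For (T2) we may assume that $\phi'$ is close to $\phi$. We may also assume that $W$ is torsion, since maps from $U$ lift to $W/T^t[-1]$ for large $t$. Take $\phi'<\psi<\phi$. By \eqref{eq:small}, the orders of $\sbb_N^\psi U$ and $\sa_N^\psi W$ tend to zero. So $\Hom(U[j],W)$ is killed by every positive power of $T$ for $j\ge0$, and vanishes.

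For (T1), choose $\phi_k$ strictly decreasing to $\phi$, with $\phi_1<\phi+1$. Choose increasing $N_k$ so that $T^{2^{-k}}$ kills $\sa_{N_k}^{\phi_k}\sbb_{N'}^{\phi_{k+1}}F$ for all $N'\ge N_k$. Write $\alpha_k\colon F_k=\sa^{\phi_k}_{N_k}F\to F$. Then $T^{2^{-k}}\alpha_k$ lifts to a map $F_k\to F_{k+1}$. The maps $T^{2^{1-k}}\alpha_k$ are compatible, and define $F'=\colim F_k\to F$.

The object $F'$ is torsion, and has finite mass by \eqref{eq:lsc}. The cone $F''$ is a colimit of extensions of $\sbb_{N_k}^{\phi_k}F$ by objects whose order tends to zero. The linear test bounds and Lemma~\ref{lem:linear} give $F'\ge\phi$ and $F''\le\phi+1$.
\end{proof}

\section{Perron's method}\label{sec:perron}

We now vary the form. A violation of a phase bound is detected by a morphism from some $J_\tau$, and taking its cone is the analogue of the bump construction for subsolutions. The truncations for a nearby form keep the mass bounded during this process.

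\begin{theorem}\label{thm:trunc}
Every positive form admits truncations. In (T1), $F'$ can be chosen so that $\Hom(F',W)=0$ for all $W\le\phi+1$ of finite mass.
\end{theorem}

\begin{proposition}\label{prop:perron}
Let $\Omega_1$ admit truncations, and let $\Omega$ be positive with $|\theta-\theta_1|\le\eps=\frac1{10}$. Then the conclusion of Theorem~\ref{thm:trunc} holds for $\Omega$.
\end{proposition}

\begin{proof}
Fix $\phi$, and let $\eta$ be small, independently of $\phi$. Call the following objects \emph{generators}:
\begin{enumerate}[(a)]
\item $J_\tau[-j]$, where $\tau$ has small support, $\max f\le\eta$, and $\theta(\tau)-j>\phi$;
\item torsion objects of finite mass with $\theta_1\ge\phi+2\eps$.
\end{enumerate}
An object $J_\tau$ is the cone of a map $\cO(u)\to\cO(w)$ which is invertible outside $\supp f$. So every generator has finite mass and satisfies $\theta\ge\phi$. Generators have no morphisms of degree $\le0$ to an object of finite mass with $\theta\le\phi+1$. For (a) this is Lemma~\ref{lem:phase}, and for (b) it is (T2) for $\Omega_1$.

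Let $F$ have finite mass and be killed by $T^\eta$. Call a triangle $D\to F\to G$ \emph{admissible} if $D$ is a finite extension of generators and $G$ satisfies $\theta_1\le\phi+1+2\eps$. Truncation for $\Omega_1$ provides one.

\textbf{Step 1:} \textit{A priori bounds.}
The object $D[1]$ has $\theta_1\ge\phi+1-\eps>\phi+2\eps$. So $\Hom(D[1],G)=0$ by (T2) for $\Omega_1$. The endomorphism $T^\eta$ of $G$ factors through $D[1]$, and hence vanishes. Thus $T^{2\eta}$ kills $D$.

Next, $V_D\le V_F+V_{G[-1]}$, and $G[-1]$ has $\theta\le\phi+3\eps$. Since $D\ge\phi$, we get $V_D(\theta\notin[\phi,\phi+3\eps])\le\|V_F\|$. Corollary~\ref{cor:cal} gives
\begin{equation}\label{eq:apriori}
\|V_D\|\le C\|V_F\|
\end{equation}
for every admissible triangle.

\textbf{Step 2:} \textit{Enlargement.}
Given a map $J\to G$ from a generator of type (a), take its cone, which is killed by $T^{2\eta}$. Truncate the cone for $\Omega_1$ at the phase $\phi+2\eps$. This gives a map $G\to G'$ which kills $J\to G$, and $F\to G'$ is again admissible.

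Fix a countable $C^2$-dense family of generators of type (a). The bars of each module $\Hom(J,G)$ tend to zero, because nearby translates of the test have finitely many bars. So this module is countably generated up to $\fm$-torsion. By diagonal enumeration we obtain admissible triangles $D_i\to F\to G_i$, with maps $G_i\to G_{i+1}$, such that each of these countably many morphisms is killed at a later stage.

Put $F'=\colim D_i$ and $F''=\colim G_i$. They have order $O(\eta)$, and they have finite mass by \eqref{eq:apriori}, Corollary~\ref{cor:tri}(3) and \eqref{eq:lsc}. Tests commute with colimits, so Lemma~\ref{lem:phase} gives $F'\ge\phi$ and $F''\le\phi+1$. The orthogonality of the generators passes to $F'$. This proves (T1) in the stronger form.

\textbf{Step 3:} \textit{Orthogonality.}
Let $U\ge\phi$ be torsion, and let $\phi-1<\phi'<\phi$. The object $U$ is a summand of $U/T^t$ for large $t$. That object is an iterated extension of copies of $U/T^\eta\ge\phi$, with $\eta$ as small as we like. So we may assume that $U$ has small order. Apply Step 2 at the phase $\phi'$. The resulting $U''$ is an extension of $U'[1]$ by $U$, so its phases lie in $[\phi,\phi'+1]$. It vanishes by Corollary~\ref{cor:cal}. Hence $U=U'$, which proves (T2).
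\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trunc}]
By Theorem~\ref{thm:flat} and Proposition~\ref{prop:perron}, it suffices to show that the space of positive forms is path-connected. No closedness is required along the path.

Put $\zeta=x+\sqrt{-1}\,p$. A Lagrangian plane is given by $\bar\zeta=S\zeta$, with $S$ symmetric and unitary. On it $\Omega_z=\Phi_z(S)\,d\zeta_1\wedge\dots\wedge d\zeta_n$ for a polynomial $\Phi_z$. Along the loop $e^{\sqrt{-1}t}P$, $0\le t\le\pi$, the argument of every positive form increases by $n\pi$. Hence $\lambda\mapsto\Phi_z(\lambda S)$ has winding number zero on the unit circle, and has no zeros in the unit disc.

Replacing $d\bar\zeta$ by $\lambda\,d\bar\zeta$, for $0\le\lambda\le1$, therefore joins $\Omega$ to $\Phi_z(0)\,d\zeta_1\wedge\dots\wedge d\zeta_n$ through forms which vanish on no Lagrangian plane. They are positive by \cite[Section 3.3.1]{HKKP}. Finally, $z\mapsto\Phi_z(0)$ is null-homotopic.
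\end{proof}

\section{Minimizing flow and stability}\label{sec:flow}

From now on $\Omega$ is smooth and closed. We use Theorem~\ref{thm:trunc} to define a flow in discrete time which separates the phases above $\phi$ from those below it. The main point is that finitely many steps produce an exact splitting.

\subsection{Splitting at a given phase}

Fix $\phi$. Let $\cW$ be the class of objects of finite mass which are $\le\phi+1$. Let $\cU$ be the class of objects of finite mass which are $\ge\phi$ and left orthogonal to $\cW$. Both classes are closed under extensions.

Given $F$ of finite mass, Theorem~\ref{thm:trunc} provides a triangle $U\to F/T^\eta\to W$ of torsion objects, with $U\in\cU$ and $W\in\cW$. Put $F_1=\fib(F\to W)$. The octahedral axiom factors $T^\eta$ as $F\to F_1\to F$, with cones $U$ and $W$. Iterating from $F_0=F$, we obtain maps
\begin{equation}\label{eq:flow}
F_i\xrightarrow{\ \alpha\ }F_{i+k}\xrightarrow{\ \beta\ }F_i,\qquad\beta\alpha=T^{k\eta},\qquad\cone\alpha\in\cU,\qquad\cone\beta\in\cW.
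\end{equation}
By Corollary~\ref{cor:tri}, $V_{F_{i+k}}\le V_{F_i}$ on $\{\theta<\phi\}$ because of $\alpha$, and on $\{\theta>\phi\}$ because of $\beta$. The period $Z(F_i)$ is constant by Proposition~\ref{prop:cycle}. The identity
\begin{equation}\label{eq:excess}
m(F)=\operatorname{Re}\bigl(e^{-\pi\sqrt{-1}\phi}Z(F)\bigr)+\int\bigl(1-\cos\pi(\theta-\phi)\bigr)|\Omega|\,dV_F
\end{equation}
then shows that $m(F_i)$ is non-increasing.

\begin{proposition}\label{prop:split}
There is a triangle $S\to F^\sharp\to Q$ of objects of finite mass, with $F^\sharp\cong F$ in $\sT_K$, $S\ge\phi$ and $Q\le\phi$. Moreover, $V_S+V_Q\le V_F$ on $\{\theta\ne\phi\}$, and $m(S)+m(Q)\le m(F)$.
\end{proposition}

\begin{proof}
\textbf{Step 1:} \textit{The quotient.}
Let $Q$ be the colimit of the $F_i$ along $\alpha$. It has finite mass by \eqref{eq:lsc}. Take a test with $\theta(\tau)-j>\phi$ and $\max f\le k\eta$. On $H^j(\,\cdot\,;\tau)$ the map $\beta\alpha$ is zero, while $\beta$ is injective by Lemma~\ref{lem:phase}. So $\alpha$ is zero there, and $H^j(Q;\tau)=0$. Hence $Q\le\phi$.

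Put $S_i=\fib(F_i\to Q)$. Then $S_i[1]=\colim_k\cone(F_i\to F_k)$ lies in $\cU$. In particular $V_Q\le V_F$ on $\{\theta<\phi\}$. We also have $V_{S_i}\le V_{F_i}\le V_F$ on $\{\theta>\phi\}$.

\textbf{Step 2:} \textit{The subobject.}
By Lemma~\ref{lem:gen}, $S_0$ is a $c$-retract of a finite extension of line bundles. Put $b=c+1$, and choose $a=k\eta>b$. Since $\colim S_i/T^a=0$, there is an $i$ such that the map $s\colon S_0\to S_i$ has $T^bs$ divisible by $T^a$. Note that $\cone s\in\cU$.

Apply $k$ steps of the flow to $S_i$. We get $S_i\xrightarrow{\alpha}S\xrightarrow{\beta}S_i$ as in \eqref{eq:flow}. Let $r\colon S_i\to W=\cone\beta$. The triangle $\cone\alpha\to S_i/T^a\to W$ and the orthogonality of $\cU$ and $\cW$ show that $T^a$ kills $W$. Therefore $T^brs=0$. As $\Hom(\cone s,W)=0$, we obtain $T^br=0$. So $T^b=\beta\alpha'$ for some $\alpha'\colon S_i\to S$.

The difference $\alpha-T^{a-b}\alpha'$ is killed by $\beta$, so it factors through a map $S_i\to W[-1]$. This map vanishes because $S_i[1]\in\cU$. Thus $\alpha$ is divisible by a positive power of $T$. By Corollary~\ref{cor:tri}(2), $V_S\le V_{\cone\alpha}$, and so $S\ge\phi$.

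Let $F^\sharp$ be the pushout of $S_i\to F_i$ along $\alpha$. It is isomorphic to $F$ in $\sT_K$, and it sits in the required triangle. On $\{\theta>\phi\}$ we have $V_S\le V_{S_i}\le V_F$. The mass inequality follows from \eqref{eq:excess} and $Z(S)+Z(Q)=Z(F)$.
\end{proof}

\subsection{The stability condition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mathcal D\subset\sT_K$ be the triangulated subcategory of objects having a model of finite mass and bounded phase. Let $\mathcal D_\phi$ consist of those having a model of finite mass and constant phase $\phi$. Any extension class in $\sT_K$ can be rescaled to one in $\sT$, so $\mathcal D_\phi$ is closed under extensions.

\emph{Vanishing of morphisms.} Let $U\ge\phi$ and $W\le\phi'<\phi$. By (T2), $\Hom(U/T,W[j])=0$ for $j\le1$. So $\RHom(U,W)/T$ has no cohomology in degrees $\le0$. By completeness, neither does $\RHom(U,W)$.

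\emph{Support property.} Suppose that $F\ne0$ has phases in an interval of length at most $\frac12$. Then $\arg Z(F)/\pi$ lies in that interval, and
\[
|Z(F)|\ge m(F)/\sqrt2\ge c\,\|[CC(F)]\|.
\]
This proves the support property. Since $m(F)>0$, the integral class $[CC(F)]$ is nonzero. So $m(F)\ge c_0$ for a constant $c_0>0$.

\emph{Harder--Narasimhan filtrations.} Let $F$ have finite mass and bounded phase. Finitely many applications of Proposition~\ref{prop:split} filter it by objects whose phases lie in consecutive intervals of length at most $\frac12$. Let $F'$ be a nonzero piece, and split it at $\phi=\arg Z(F')/\pi$.

If $S$ or $Q$ vanishes, the other has central charge of phase $\phi$, while all of its phases lie on one side of $\phi$ and within $\frac12$ of it. Hence its phase is constant. If neither vanishes, both have mass at most $m(F')-c_0$, and we continue by induction.

We arrive at a filtration by objects of constant, weakly decreasing phases. These phases lie in $[\phi_-(F),\phi_+(F)]$, and the total mass is at most $m(F)$. Merging equal phases gives the Harder--Narasimhan filtration, together with the inequalities in (2). An iterated extension of constant-phase models of the factors attains equality.

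\emph{The category.} We have constructed a stability condition on $\mathcal D$. So $\mathcal D$ has a bounded $t$-structure, and is idempotent complete~\cite{LC}. It contains the $\cO(q_k)$, and by Lemma~\ref{lem:gen} it is generated by line bundles under cones and summands. Therefore $\mathcal D=D^b(\E^n)$.

Finally, in a model of constant phase all sheets through a point have the same orientation. There is no cancellation in $CC(F)$, and its support is $SS(F)$ by Lemma~\ref{lem:phase}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
After a change of coordinates in $\mathrm{Sp}(2n,\Z)$, a given subtorus is the graph of a rational matrix $A$. It is then the cycle of $\cO(\frac12Ax\cdot x)$. This bundle is semistable by (A4), so Theorem~\ref{thm:main}(1) applies. The support property bounds the period of each rational graph below by a fixed multiple of its flat volume. By density, the invariant form in the class of $\Omega$ vanishes on no Lagrangian plane.
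\end{proof}

\begin{remark}
In the terminology of \cite[Section 4.1]{HKKP}, the measures $\theta_*(|\Omega|V_F)$ are mass measures, and models of constant phase are harmonic metrics. Theorem~\ref{thm:main} establishes the categorical Donaldson--Uhlenbeck--Yau principle for them. In this case semistability already suffices for the existence of a harmonic metric.
\end{remark}

\begin{question}
The truncation problem of Sections~\ref{sec:tate} and~\ref{sec:perron} concerns objects of small order, and Theorem~\ref{thm:trunc} does not require $\Omega$ to be closed. Can it be transplanted through Darboux charts to the Fukaya category of an arbitrary compact Calabi--Yau manifold?
\end{question}

\end{document}
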